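\documentclass[onecolumn,12pt]{IEEEtran}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{orp}{Open problem}
\newenvironment{proof}{\begin{IEEEproof}}{\end{IEEEproof}}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\U}{\mathbb{U}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tr}{\mathrm{Tr}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cP}{\mathcal{P}}

\begin{document}

\title{Quaternary mubent sets are quadratic, with applications to planar functions, projective planes, MUBs and codes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $n$ be a positive integer. A set of $2^n$ functions from $\F_2^n$ to $\Z_4$ is called a \emph{mubent set} if the difference of any two of them is bent. All known examples come from quadratic forms. Our first aim is to prove that there are no others: for every $n$, each mubent set arises from a symplectic spread. The second aim is to deduce the analogue of the Dembowski--Ostrom conjecture in characteristic two, namely that every planar function on $\F_{2^n}$ has algebraic degree at most $2$. This solves a problem of Zhou. It also shows that a projective plane of even order $q$ with an abelian collineation group of order $q^2$ is a translation plane or the dual of one. The third aim is to classify the homogeneous quaternary complete sets of mutually unbiased bases (MUBs) of $\CC^{2^n}$, and the binary Kerdock sets whose codebooks admit a complex structure. The fourth aim is to show that every $\Z_4$-linear code with the parameters of an extended Preparata code comes from a commutative semifield.
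\end{abstract}

\section{Introduction}

Let $n$ be a positive integer, $q=2^n$ and $V=\F_2^n$, and write $\ii=\sqrt{-1}$. The \emph{Walsh transform} of a function $\phi:V\to\Z_4$ is
\[
\mathcal W_\phi(\lambda)=\sum_{x\in V}\ii^{\phi(x)}(-1)^{\lambda\cdot x},\qquad \lambda\in V,
\]
and $\phi$ is \emph{bent} if $|\mathcal W_\phi(\lambda)|^2=q$ for all $\lambda$. Following Kantor \cite{Kan26}, we call a set of $q$ functions $V\to\Z_4$ a \emph{mubent set} if the difference of any two distinct members is bent. Such a set yields $q+1$ mutually unbiased bases of $\CC^q$, which is the largest possible number.

A function $\phi:V\to\Z_4$ is \emph{quadratic} if
\begin{equation}\label{eq:quad}
\phi(x+y)-\phi(x)-\phi(y)+\phi(0)=2\,xMy^\top\qquad(x,y\in V)
\end{equation}
for a symmetric binary matrix $M$, called the \emph{matrix of} $\phi$. In other words, $\phi-\phi(0)$ is a $\Z_4$-valued quadratic form in the sense of Brown \cite{Bro72}. Write $\hat s\in\{0,1\}\subset\Z_4$ for the lift of $s\in\F_2$. The basic example is then
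\[
Q_M(x)=\sum_{j}\widehat{M_{jj}}\,\hat x_j+2\sum_{j<k}M_{jk}x_jx_k .
\]
A \emph{symmetric spread set} is a set of $q$ symmetric binary $n\times n$ matrices whose pairwise differences are nonsingular. It is the coordinate form of a symplectic spread of $\F_2^{2n}$. Mubent sets have been obtained from the following sources.
\begin{itemize}
\item A symmetric spread set $\{M_1,\dots,M_q\}$ gives the mubent set $\{Q_{M_1},\dots,Q_{M_q}\}$. This is the construction of $\Z_4$-Kerdock codes by Calderbank, Cameron, Kantor and Seidel \cite{CCKS97}.
\item A cyclic bent function gives a mubent set by a construction of Ding, Mesnager, Tang and Xiong \cite[Section IV]{DMTX18}.
\item A planar function on $\F_{2^n}$, as defined below, gives a mubent set \cite{Abd15}.
\end{itemize}
The last two constructions place no restriction on the degree, and bent functions of high degree are plentiful. Nevertheless, as Kantor observes in \cite{Kan26}, every known mubent set consists of quadratic functions. In characteristic $3$ the analogous sets need not be quadratic, because of the Coulter--Matthews functions \cite{CM97}. One may always add a fixed function to all members of a mubent set, so the question takes the following form.

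\begin{orp}\label{orp:mubent}
Is there a mubent set in which the difference of two members is not quadratic?
\end{orp}

We prove that the answer is negative for every $n$ (Theorem \ref{thm:main}). No symmetry, additive structure or degree bound is assumed. The proof is short. The values $\ii^{\phi(x)}$ of a mubent set form a square matrix. After division by $(1+\ii)^n$, its Gram matrix is invertible modulo $1+\ii$, and the reduction does not change when the rows are multiplied by characters of $V$. This forces a strong divisibility property of the character sums over all affine subspaces, which only quadratic functions have.

Bounding the degree through the divisibility of Walsh coefficients goes back to Rothaus \cite{Rot76}, and Beierle and Beyne \cite{BB25} used $p$-adic estimates to bound the degree of planar functions in odd characteristic. Their bounds grow linearly with $n$. The rank computation that we use is of the same kind as the one behind the bounds of Blokhuis and Moorhouse \cite{BM95} for partial ovoids.

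The first application concerns planar functions. For odd $p$, a function $F$ on $\F_{p^n}$ is planar if $x\mapsto F(x+u)-F(x)$ is a permutation for each $u\ne0$ \cite{DO68}. The Dembowski--Ostrom conjecture asserts that such a function has algebraic degree $2$, and it fails for $p=3$ \cite{CM97}. Zhou \cite{Zho13} found the appropriate notion in characteristic two. A function $F:\F_{2^n}\to\F_{2^n}$ is \emph{planar} (or \emph{pseudo-planar}) if
\begin{equation}\label{eq:planar}
x\longmapsto F(x+u)+F(x)+ux
\end{equation}
is a permutation for each $u\neq0$. He raised the following question \cite[Section 3]{Zho13}.

\begin{orp}\label{orp:planar}
Is there a planar function on $\F_{2^n}$ of algebraic degree greater than $2$?
\end{orp}

Planar monomials were studied by Schmidt and Zhou \cite{SZ14} and by M\"uller and Zieve \cite{MZ15}. Bartoli and Schmidt \cite{BS19} classified the planar polynomials of degree at most $2^{n/4}$. Further quadratic examples can be found in \cite{Qu16}. We answer Open problem \ref{orp:planar} in the negative for all $n$.

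The second application concerns projective planes of order $q$ with an abelian collineation group of order $q^2$. Their study was begun by Dembowski, Piper and Ostrom \cite{DP67,DO68}. The order of such a plane is a prime power, by theorems of Ganley \cite{Gan76} for even order and of Blokhuis, Jungnickel and Schmidt \cite{BJS02} for odd order. These theorems do not determine the plane. We show that in even order it is always a translation plane or a dual translation plane, and that type (b) of the Dembowski--Piper classification consists exactly of the commutative semifield planes. For type (f) of that classification, Low and Schmidt \cite{LS26} have recently shown that the plane is Desarguesian when the group is abelian. Their argument also reduces cyclotomic integers modulo a prime ideal.

The third application concerns MUBs and codebooks. A complete set of MUBs of $\CC^q$ is a codebook meeting the Levenshtein bound, and a set of $2^{m-1}$ Boolean functions in $m$ variables with pairwise bent sums gives a real codebook meeting that bound \cite{CCKS97,ZDL14}. We classify the quaternary complete sets that are homogeneous in the sense of Belovs and Smotrovs \cite{BeS08}, without assuming that the underlying Hadamard matrix is a character table. In the real case we prove that the sums are quadratic precisely when the codebook admits a complex structure.

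The fourth application concerns codes. Hammons, Kumar, Calderbank, Sloane and Sol\'e \cite{HKCSS94} found $\Z_4$-linear codes with the parameters of the extended Preparata codes. Many more were constructed from semifields in \cite{CCKS97,KW04}. Borges, Phelps, Rif\`a and Zinoviev \cite{BPRZ03} determined the rank and kernel of an arbitrary code of this kind, and Schmidt and Zhou \cite{SZ14} obtained one from every planar function with $n\ge3$ odd. We show that semifields account for all of these codes.

The remaining sections are arranged in the following way. Section \ref{sec:pre} collects facts about quadratic functions and Gaussian integers. Section \ref{sec:main} classifies mubent sets (Theorem \ref{thm:main}). Section \ref{sec:planes} treats planar functions (Theorem \ref{thm:planar}), relative difference sets (Theorem \ref{thm:rds}) and planes (Theorem \ref{thm:plane}). Section \ref{sec:mub} treats MUBs (Theorem \ref{thm:mub}) and real codebooks (Theorem \ref{thm:real}), and Section \ref{sec:codes} treats codes (Theorem \ref{thm:codes}). Section \ref{sec:conc} contains a summary and the questions that remain open.

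\section{Preliminaries}\label{sec:pre}

For $s\in\F_2$ we write $2s$ for $2\hat s\in\Z_4$. The same notation is used for binary vectors and Boolean functions. The map $s\mapsto2s$ is additive, and
\begin{equation}\label{eq:lift}
\widehat{s+t}=\hat s+\hat t+2st .
\end{equation}
Every $\phi:V\to\Z_4$ has a unique expression $\phi=\hat\ell+2g$ with Boolean functions $\ell$ and $g$.

A \emph{$d$-flat} is a coset of a $d$-dimensional subspace of $V$. We use two standard facts about a Boolean function $g$; see \cite{Car21}. If $g$ has even weight on every $d$-flat, then $\deg g<d$. Also, $\deg g\le2$ if and only if $g(x+y)+g(x)+g(y)+g(0)$ is bilinear.

Since $|\mathcal W_\phi|^2$ is the Fourier transform of the autocorrelation of $\ii^\phi$, the function $\phi$ is bent if and only if
\begin{equation}\label{eq:auto}
\sum_{x\in V}\ii^{\phi(x+u)-\phi(x)}=0\qquad\text{for all }u\ne0 .
\end{equation}
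The quadratic functions form an additive group, and the matrix of a sum is the sum of the matrices. The next lemma is well known.

\begin{lemma}\label{lem:quad}
Let $\phi=\hat\ell+2g$ be a function from $V$ to $\Z_4$.

(1) $\phi$ is quadratic if and only if $\deg\ell\le1$ and $\deg g\le2$.

(2) $\phi$ is quadratic with matrix $M$ if and only if $\phi(x)=Q_M(x)+2\lambda\cdot x+c$ for some $\lambda\in V$ and $c\in\Z_4$.

(3) A quadratic function is bent if and only if its matrix is nonsingular.
\end{lemma}

\begin{proof}
(1) If $\ell$ is linear, then $\hat\ell$ is quadratic by (\ref{eq:lift}), and so is $\widehat{1+\ell}=1-\hat\ell$. Moreover, $2g$ is quadratic if and only if $\deg g\le2$. This proves sufficiency. If $\phi$ is quadratic, then reducing (\ref{eq:quad}) modulo $2$ shows that $\ell$ is affine. Hence $2g=\phi-\hat\ell$ is quadratic.

(2) By (\ref{eq:lift}), $Q_M$ is quadratic with matrix $M$. So $\phi$ is quadratic with matrix $M$ if and only if $\phi-\phi(0)-Q_M$ is additive. The additive maps $V\to\Z_4$ are the maps $x\mapsto2\lambda\cdot x$.

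(3) By (\ref{eq:quad}), the sum in (\ref{eq:auto}) equals $\ii^{\phi(u)-\phi(0)}\sum_x(-1)^{xMu^\top}$. It vanishes if and only if $Mu^\top\neq0$.
\end{proof}

Put $\U=\{\pm1,\pm\ii\}$ and $\pi=1+\ii$. Then $\pi$ is a prime of $\Z[\ii]$ and $2=-\ii\pi^2$. Let
\[
R=\{\alpha/\beta:\ \alpha,\beta\in\Z[\ii],\ \pi\nmid\beta\}.
\]
This is a local ring with maximal ideal $\pi R$ and residue field $\F_2$. Hence a square matrix over $R$ has an inverse over $R$ if and only if it is invertible modulo $\pi$. A congruence between matrices includes the assertion that their entries lie in $R$. A Gaussian integer lies in $\pi^kR$ if and only if it is divisible by $\pi^k$ in $\Z[\ii]$.

Every element of $\U$ is congruent to $1$ modulo $\pi$. By unique factorisation, the Gaussian integers of norm $2^n$ are the elements of $\pi^n\U$. Therefore
\begin{equation}\label{eq:norm}
z\in\Z[\ii],\quad|z|^2=q\qquad\Longrightarrow\qquad\pi^{-n}z\equiv1\pmod\pi .
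\end{equation}

Vectors are rows, and the product of two vectors in $\CC^q$ is taken coordinatewise. We write $\one$ for the all-one vector, $I$ for the identity matrix, $J$ for the all-one matrix and $A^*$ for the conjugate transpose of $A$.

\section{The classification of mubent sets}\label{sec:main}

In this section we settle Open problem \ref{orp:mubent}.

\begin{theorem}\label{thm:main}
Let $n\ge1$ and $q=2^n$. Functions $\phi_1,\dots,\phi_q$ from $\F_2^n$ to $\Z_4$ form a mubent set if and only if
\begin{equation}\label{eq:form}
\phi_a(x)=\theta(x)+Q_{M_a}(x)+2\lambda_a\cdot x+c_a\qquad(1\le a\le q)
\end{equation}
for some function $\theta:V\to\Z_4$, some symmetric spread set $\{M_1,\dots,M_q\}$, and some $\lambda_a\in V$ and $c_a\in\Z_4$. In particular, the difference of any two members of a mubent set is quadratic.
\end{theorem}

Three lemmas precede the proof. The first is stated in a form that will be used again in Section \ref{sec:mub}. Let $\Phi$ be a $q\times q$ matrix with entries in $\U$ whose rows $\Phi_1,\dots,\Phi_q$ satisfy
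\begin{equation}\label{eq:unb}
|\Phi_a\Phi_b^*|^2=q\qquad(a\ne b).
\end{equation}
For $h\in\CC^q$ define
\[
G(h)=\pi^{-n}\,\Phi\,\diag(h)\,\Phi^* .
\]
We call $h$ \emph{admissible} if $G(h)\equiv J-I\pmod\pi$.

\begin{lemma}\label{lem:gram}
Let $\Phi$ be as above.

(1) The vector $\one$ is admissible. So is every $h\in\U^q$ that has coordinate sum $0$ and satisfies $|\Phi_a\diag(h)\Phi_b^*|^2=q$ for all $a\neq b$.

(2) The matrix $G(\one)$ is invertible over $R$, and $\Phi$ is nonsingular.

(3) Put $T(h)=\Phi\,\diag(h)\,\Phi^{-1}$. Then $G(h)=T(h)G(\one)$, and $h$ is admissible if and only if $T(h)\equiv I\pmod\pi$. Consequently a product of admissible vectors is admissible.
\end{lemma}

\begin{proof}
(1) In both cases the off-diagonal entries of $G(h)$ are congruent to $1$ by (\ref{eq:norm}). The diagonal entries equal $\pi^{-n}\sum_xh(x)$, which is $\pi^{-n}2^n$ or $0$. Both numbers lie in $\pi R$, because $n\ge1$.

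(2) Since $q$ is even,
\[
(J-I)^2=(q-2)J+I\equiv I\pmod\pi .
\]
So $G(\one)=\pi^{-n}\Phi\Phi^*$ is invertible modulo $\pi$, and hence over $R$. As $\Phi$ is square, it is nonsingular.

(3) We have $T(h)G(\one)=\pi^{-n}\Phi\,\diag(h)\,\Phi^{-1}\Phi\Phi^*=G(h)$. By (2), the congruence $G(h)\equiv G(\one)$ is therefore equivalent to $T(h)\equiv I$. Finally, $T(hh')=T(h)T(h')$.
\end{proof}

\begin{lemma}\label{lem:flat}
Let $\{\phi_1,\dots,\phi_q\}$ be a mubent set and let $A$ be a $d$-flat of $V$. Then, for all $a$ and $b$,
\[
\sum_{x\in A}\ii^{\phi_a(x)-\phi_b(x)}\equiv0\pmod{\pi^d}.
\]
\end{lemma}

\begin{proof}
Let $\Phi=(\ii^{\phi_a(x)})$, with rows indexed by $a$ and columns by $x\in V$. Put $\chi_\lambda=((-1)^{\lambda\cdot x})_{x\in V}$. Then
\[
\Phi_a\diag(\chi_\lambda)\Phi_b^*=\mathcal W_{\phi_a-\phi_b}(\lambda).
\]
Thus (\ref{eq:unb}) holds, and every $\chi_\lambda$ is admissible by Lemma \ref{lem:gram}(1). By Lemma \ref{lem:gram}(3) and $2\in\pi R$,
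\begin{equation}\label{eq:pm}
I\pm T(\chi_\lambda)\equiv0\pmod\pi\qquad(\lambda\in V).
\end{equation}
The flat $A$ is defined by $r=n-d$ equations $\lambda_j\cdot x=\epsilon_j$. Its indicator vector is
\[
\one_A=2^{-r}\prod_{j=1}^r\bigl(\one+(-1)^{\epsilon_j}\chi_{\lambda_j}\bigr).
\]
The map $T$ is linear and multiplicative, so
\[
\Phi\,\diag(\one_A)\,\Phi^*=\pi^nT(\one_A)G(\one)
=\pi^n2^{-r}\prod_{j=1}^r\bigl(I+(-1)^{\epsilon_j}T(\chi_{\lambda_j})\bigr)\cdot G(\one).
\]
By (\ref{eq:pm}), every entry of the right-hand side lies in $\pi^{n-2r+r}R=\pi^dR$. The $(a,b)$ entry of the left-hand side is the sum in the statement.
\end{proof}

\begin{lemma}\label{lem:local}
Let $\psi:V\to\Z_4$. Suppose that $\pi^d$ divides $\sum_{x\in A}\ii^{\psi(x)}$ for every $d$-flat $A$ with $d\in\{2,3\}$. Then $\psi$ is quadratic.
\end{lemma}

\begin{proof}
Write $\psi=\hat\ell+2g$, and regard the values of $\ell$ and $g$ as the integers $0$ and $1$. Since $\ii-1=\ii\pi$,
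\[
\ii^{\psi(x)}=\bigl(1+\ii\pi\ell(x)\bigr)\bigl(1-2g(x)\bigr)\equiv1+\ii\pi\ell(x)-2g(x)\pmod{\pi^3}.
\]
Let $\wt_A$ denote the Hamming weight on $A$. For a flat $A$ of dimension $2$ or $3$ we have $\pi^4\mid\#A$, and so
\begin{equation}\label{eq:exp}
\sum_{x\in A}\ii^{\psi(x)}\equiv\ii\pi\,\wt_A(\ell)-2\,\wt_A(g)\pmod{\pi^3}.
\end{equation}
Reducing (\ref{eq:exp}) modulo $\pi^2$ shows that $\ell$ has even weight on every $2$-flat. Hence $\ell$ is affine. On a $3$-flat we then have $\wt_A(\ell)\in\{0,4,8\}$, and (\ref{eq:exp}) gives $\pi^3\mid2\,\wt_A(g)$. So $g$ has even weight on every $3$-flat, and $\deg g\le2$. (If $V$ has no flats of one of these dimensions, the corresponding degree bound is automatic.) Now apply Lemma \ref{lem:quad}(1).
\end{proof}

\begin{IEEEproof}[Proof of Theorem \ref{thm:main}]
Let $\{\phi_1,\dots,\phi_q\}$ be a mubent set and put $\theta=\phi_1$. By Lemmas \ref{lem:flat} and \ref{lem:local}, each $\phi_a-\theta$ is quadratic. Let $M_a$ be its matrix. Lemma \ref{lem:quad}(2) gives (\ref{eq:form}). For $a\ne b$ the bent function $\phi_a-\phi_b$ has matrix $M_a+M_b$, which is nonsingular by Lemma \ref{lem:quad}(3). The converse follows from parts (2) and (3) of Lemma \ref{lem:quad}.
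\end{IEEEproof}

\begin{remark}
The size of the set enters through the fact that $\Phi$ is square, and smaller sets behave differently. For any permutation $\rho$ of $\F_{2^k}$, the $2^k$ functions $2\tr(ax\rho(y))$ on $\F_{2^k}^2$, with $a\in\F_{2^k}$, have pairwise bent differences. They are all quadratic only if $\rho$ is affine. Here and below $\tr$ is the absolute trace.
\end{remark}

\begin{remark}
The prime $2$ enters through (\ref{eq:norm}). For odd $p$, the normalised Walsh coefficients of a bent function reduce to $\pm1$, and both signs occur. For the functions $\tr(ax^2)$ one obtains the Paley matrix in place of $J-I$, and that matrix is singular. So the argument does not conflict with the Coulter--Matthews examples.
\end{remark}

\section{Planar functions and projective planes}\label{sec:planes}

\subsection{Planar functions in characteristic two}

The next theorem answers Open problem \ref{orp:planar}.

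\begin{theorem}\label{thm:planar}
Every planar function $F$ on $\F_{2^n}$ has algebraic degree at most $2$. That is,
\[
F(x)=\sum_{0\le j<k<n}c_{jk}\,x^{2^j+2^k}+\sum_{0\le j<n}c_j\,x^{2^j}+c
\]
with coefficients in $\F_{2^n}$.
\end{theorem}

\begin{proof}
Identify $\F_q$ with $V$ by choosing a basis. For $a\in\F_q$ let $M_a$ be the matrix of the symmetric bilinear form $\tr(axy)$, and put
\[
\phi_a(x)=Q_{M_a}(x)+2\tr(aF(x)).
\]
Then
\[
\phi_a(x+u)-\phi_a(x)=Q_{M_a}(u)+2\tr\bigl(a(F(x+u)+F(x)+ux)\bigr).
\]
Let $a\neq b$ and $u\ne0$. Since (\ref{eq:planar}) is a permutation, the sum (\ref{eq:auto}) for $\phi_a-\phi_b$ is a multiple of $\sum_{y\in\F_q}(-1)^{\tr((a+b)y)}=0$. Hence $\{\phi_a:a\in\F_q\}$ is a mubent set.

As $\phi_0=0$, Theorem \ref{thm:main} shows that each $\phi_a$ is quadratic. So is $2\tr(aF)=\phi_a-Q_{M_a}$. Thus every component $\tr(aF)$ has degree at most $2$. The largest degree of a component equals the largest binary weight of an exponent in the reduced polynomial of $F$ \cite{Car21}, which gives the stated form.
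\end{proof}

\begin{remark}
In particular, a planar monomial $cx^t$ with $c\neq0$ and $0<t<2^n$ has $t=2^j$ or $t=2^j+2^k$. Schmidt and Zhou \cite{SZ14} conjectured a complete list of planar exponents. Their conjecture is thereby reduced to exponents of binary weight two, but we do not prove it.
\end{remark}

\subsection{Relative difference sets}

Let $\Gamma$ be an abelian group of order $q^2$ with a subgroup $N$ of order $q$. A $q$-subset $D$ of $\Gamma$ is a \emph{$(q,q,q,1)$ relative difference set} if the differences of distinct elements of $D$ cover each element of $\Gamma\setminus N$ exactly once. Ganley \cite{Gan76} proved the following for an arbitrary even integer $q$: if such a set exists, then $q=2^n$ for some $n$, $\Gamma\cong\Z_4^n$ and $N=2\Gamma$. A short proof is given in \cite{Jun87}. We may therefore take $\Gamma=\Z_4^n$ and $N=2\Z_4^n$.

A \emph{commutative presemifield} $\bS=(V,+,\circ)$ is given by a commutative biadditive product on $V$ without zero divisors. It is isotopic to a commutative semifield, that is, to one with an identity element. The map $L(x)=x\circ x$ is additive and bijective. Passing to the isotopic product $L^{-1}(x\circ y)$, we may assume that $x\circ x=x$ for all $x$. We then call $\bS$ \emph{normalised}.

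Let $\bS$ be normalised, and write the $k$th coordinate of $x\circ y$ as $xB_ky^\top$. Define
\[
r_\bS(x)=\bigl(Q_{B_1}(x),\dots,Q_{B_n}(x)\bigr)\in\Z_4^n,\qquad D_\bS=\{r_\bS(x):x\in V\}.
\]
The reduction of $Q_B(x)$ modulo $2$ is $xBx^\top$. Hence
\begin{equation}\label{eq:r}
r_\bS(x)\bmod2=x,\qquad r_\bS(x+y)=r_\bS(x)+r_\bS(y)+2(x\circ y).
\end{equation}
For $u\ne0$ the differences $r_\bS(x+u)-r_\bS(x)$ therefore run once through the coset $\hat u+N$. So $D_\bS$ is a relative difference set. This construction is classical; see \cite{GJ03,Zho13}. We now prove its converse.

\begin{theorem}\label{thm:rds}
Let $D$ be a $(q,q,q,1)$ relative difference set in $\Z_4^n$, translated so that $0\in D$. Then $D=\alpha(D_\bS)$ for some normalised commutative presemifield $\bS$ and some automorphism $\alpha$ of $\Z_4^n$.
\end{theorem}

\begin{proof}
The set $D$ meets every coset of $N$ once. Write $D=\{r(x):x\in V\}$ with $r(x)\bmod2=x$, so that $r(0)=0$. For $a\in V$ put $\phi_a(x)=\hat a\cdot r(x)$.

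Let $a\ne b$ and $u\ne0$. The differences $r(x+u)-r(x)$ run once through $\hat u+N$. The character $z\mapsto\ii^{(\hat a-\hat b)\cdot z}$ is nontrivial on $N$, so its sum over this coset is $0$. By (\ref{eq:auto}), the $\phi_a$ form a mubent set. As $\phi_0=0$, Theorem \ref{thm:main} shows that every $\phi_a$ is quadratic. In particular, every coordinate of $r$ is quadratic. Hence
\[
r(x+y)=r(x)+r(y)+2(x\circ y)
\]
for a commutative biadditive product $\circ$ on $V$. Taking $y=x$ gives $x\circ x=x$. For $u\ne0$ the map $x\mapsto r(x+u)-r(x)$ is injective, and hence so is $x\mapsto x\circ u$. Thus $\bS=(V,+,\circ)$ is a normalised commutative presemifield.

By (\ref{eq:r}), the map $r-r_\bS$ is additive. So $r(x)=r_\bS(x)+2(xC)$ for a binary matrix $C$. The automorphism $\alpha(z)=z+2z\hat C$ of $\Z_4^n$ maps $r_\bS(x)$ to $r(x)$.
\end{proof}

\begin{remark}
Zhou \cite[Section 3]{Zho13} showed that the relative difference sets of two commutative semifields of order $2^n$ are equivalent if and only if the semifields are isotopic. By Theorem \ref{thm:rds}, the equivalence classes of all abelian $(2^n,2^n,2^n,1)$ relative difference sets are thus in bijection with the isotopy classes of commutative semifields of order $2^n$.
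\end{remark}

\subsection{Planes of even order with a large abelian group}

The affine plane of a presemifield has point set $V\times V$ and lines $x=c$ and $y=x\circ s+c$. Isotopic presemifields give isomorphic planes.

We need the theorem of Dembowski and Piper \cite{DP67} in the following form; see also \cite{GS75,GJ03}. Let $\Gamma$ be an abelian collineation group of order $q^2$ of a projective plane of order $q$. Then $\Gamma$ has one of two types.
\begin{itemize}
\item \emph{Type (b).} The group fixes a flag $(P,L)$, and it acts regularly on the points off $L$ and on the lines missing $P$. If the points off $L$ are identified with $\Gamma$, then the lines other than $L$ are the cosets of a subgroup $N$ and the translates of a $(q,q,q,1)$ difference set relative to $N$.
\item \emph{Type (c).} The group consists of all elations with a given axis, or of all elations with a given centre. The plane is then a translation plane or a dual translation plane.
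\end{itemize}

\begin{theorem}\label{thm:plane}
A projective plane of even order $q$ has an abelian collineation group of order $q^2$ and type (b) if and only if it can be coordinatised by a commutative semifield. Consequently, every projective plane of even order $q$ with an abelian collineation group of order $q^2$ is a translation plane or a dual translation plane.
\end{theorem}

\begin{proof}
Let $\bS$ be a normalised commutative presemifield. Give the element $r_\bS(x)+2y$ of $\Z_4^n$ the coordinates $(x,y)\in V\times V$. The cosets of $N$ become the lines $x=c$. By (\ref{eq:r}),
\[
r_\bS(x+s)+r_\bS(s)+2b=r_\bS(x)+2\bigl((x+s)\circ s+b\bigr).
\]
So the translate $D_\bS+r_\bS(s)+2b$ is the line $y=x\circ s+s+b$. Hence the plane defined by $D_\bS$ is the plane of $\bS$, and $\Z_4^n$ acts on it as a group of type (b).

Conversely, by Ganley's theorem and Theorem \ref{thm:rds}, every plane of even order with an abelian group of type (b) is defined by some $D_\bS$. The last assertion follows because semifield planes are translation planes.
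\end{proof}

\begin{remark}
Both assertions fail in odd order, as the Coulter--Matthews planes show \cite{CM97}.
\end{remark}

\section{Mutually unbiased bases and codebooks}\label{sec:mub}

\subsection{Quaternary complete sets of MUBs}

Two orthonormal bases of $\CC^q$ are \emph{mutually unbiased} if $|vw^*|^2=1/q$ whenever $v$ lies in the first and $w$ in the second. A set of $q+1$ MUBs is \emph{complete}. The vectors of a complete set form a complex projective $2$-design \cite{KR05}, which means that
\begin{equation}\label{eq:design}
\sum_v|wv^*|^4=2\qquad\text{for every unit vector }w\in\CC^q .
\end{equation}
Let $\cB_\infty$ be the standard basis. For $\phi:V\to\Z_4$ put
\[
\cB(\phi)=\bigl\{q^{-1/2}\bigl(\ii^{\phi(x)}(-1)^{\lambda\cdot x}\bigr)_{x\in V}:\ \lambda\in V\bigr\}.
\]
The bases $\cB_\infty,\cB(\phi_1),\dots,\cB(\phi_q)$ are mutually unbiased exactly when the $\phi_a$ form a mubent set. For a symmetric spread set, the bases $\cB_\infty$ and $\cB(Q_{M_a})$ are those of \cite{CCKS97}. They are joint eigenbases of commuting Pauli operators, also known as stabilizer bases.

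We call a complete set $\{\cB_\infty,\cB_1,\dots,\cB_q\}$ \emph{quaternary} if all vectors of $\cB_1,\dots,\cB_q$ lie in $q^{-1/2}\U^q$. It is \emph{homogeneous} \cite{BeS08} if, in addition, $\cB_a$ consists of the rows of $q^{-1/2}H\diag(\Phi_a)$, where $\Phi_a\in\U^q$ and $H$ is one fixed complex Hadamard matrix with entries in $\U$.

\begin{theorem}\label{thm:mub}
Let $q=2^n$. Every homogeneous quaternary complete set of MUBs of $\CC^q$ equals $\{\cB_\infty,\cB(Q_{M_1}),\dots,\cB(Q_{M_q})\}$ for some symmetric spread set, up to a monomial unitary transformation and scalar multiples of the vectors.
\end{theorem}

The proof uses the following lemma, which does not require homogeneity.

\begin{lemma}\label{lem:parity}
If $q^{-1/2}\ii^{\phi}$ and $q^{-1/2}\ii^{\phi'}$ belong to the same basis of a quaternary complete set in $\CC^q$, then $\phi'-\phi$ is constant modulo $2$.
\end{lemma}

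\begin{proof}
We may assume that the two vectors are distinct and lie in $\cB_1$. Let $\Phi$ be a matrix whose $a$th row is $\sqrt q$ times a vector of $\cB_a$, with $\Phi_1=\ii^\phi$. Then (\ref{eq:unb}) holds.

Put $w=\ii^{\phi'}-\ii^\phi$. We have $w\Phi_1^*=-q\in\pi^{n+1}R$. For $b\ne1$, the number $w\Phi_b^*$ is a difference of two Gaussian integers of norm $q$, so it lies in $\pi^{n+1}R$ by (\ref{eq:norm}). Lemma \ref{lem:gram}(2) now gives
\[
w=(\pi^{-n}w\Phi^*)\,G(\one)^{-1}\Phi=\pi c\,\Phi\qquad\text{with }c\in R^q .
\]
Since $\Phi\equiv J\pmod\pi$, all coordinates of $w$ are congruent modulo $\pi^2$. On the other hand, $\pi^2$ divides $w(x)$ if and only if $\phi'(x)-\phi(x)$ is even.
\end{proof}

\begin{IEEEproof}[Proof of Theorem \ref{thm:mub}]
Multiplying the rows of $H$ by elements of $\U$ only rescales the vectors, and factors on the columns can be absorbed into the $\Phi_a$. So we may assume that the first row and the first column of $H$ consist of ones. By Lemma \ref{lem:parity}, $H$ is then real.

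Let $\Phi$ be the matrix with rows $\Phi_a$. It satisfies (\ref{eq:unb}), and each row of $H$ is admissible by Lemma \ref{lem:gram}(1). By Lemma \ref{lem:gram}(3), every product of rows of $H$ is admissible.

We show that the rows of $H$ form a group. Let $h$ and $h'$ be rows, and consider the unit vector $w=q^{-1/2}hh'\Phi_1$. Let $b\neq1$ and $v=q^{-1/2}h''\Phi_b\in\cB_b$. The Gaussian integer $q\,wv^*$ equals $\pi^nG(hh'h'')_{1b}$, so it is nonzero and divisible by $\pi^n$. Therefore $|wv^*|^2\ge1/q$. These $q$ numbers have sum $1$ as $v$ runs through $\cB_b$, so they all equal $1/q$. The same equality holds for $v\in\cB_\infty$.

The $q$ bases other than $\cB_1$ thus contribute $1$ to the sum (\ref{eq:design}). Hence
\[
\sum_{v\in\cB_1}|wv^*|^4=1=\sum_{v\in\cB_1}|wv^*|^2 ,
\]
and $w$ is a multiple of a vector of $\cB_1$. So $hh'$ is a multiple of a row of $H$. Comparing first coordinates shows that it equals that row.

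The rows of $H$ therefore form an elementary abelian group of order $q$. The columns of $H$ are distinct characters of this group. We can thus label the coordinates by $V$ so that the rows are the vectors $\chi_\lambda$. Writing $\Phi_a=\ii^{\phi_a}$, we obtain $\cB_a=\cB(\phi_a)$, and the $\phi_a$ form a mubent set. Now apply Theorem \ref{thm:main} and multiply all vectors by $\diag(\ii^{-\theta})$.
\end{IEEEproof}

\subsection{Real codebooks from binary Kerdock sets}

Let $m=n+1$ be even. A \emph{binary Kerdock set} is a set $\mathcal K=\{f_1,\dots,f_q\}$ of $q=2^{m-1}$ Boolean functions on $\F_2^m$, of any degree, whose pairwise sums are bent. Its codebook $\mathcal C(\mathcal K)$ consists of the standard basis of $\mathbb R^{2q}$ and the $q$ bases
\[
\bigl\{2^{-m/2}\bigl((-1)^{f_a(x)+\lambda\cdot x}\bigr)_{x\in\F_2^m}:\ \lambda\in\F_2^m\bigr\},\qquad1\le a\le q .
\]
Vectors from different bases have inner product $\pm2^{-m/2}$. A \emph{complex structure} on $\mathcal C(\mathcal K)$ is an orthogonal map $\sigma$ with $\sigma^2=-I$ that permutes the vectors $\pm v$, $v\in\mathcal C(\mathcal K)$.

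\begin{theorem}\label{thm:real}
For a binary Kerdock set $\mathcal K$, the following conditions are equivalent.

(1) Every sum $f_a+f_b$ has degree at most $2$.

(2) There is a vector $u\ne0$ such that the derivative of every $f_a+f_b$ in the direction $u$ is affine.

(3) The codebook $\mathcal C(\mathcal K)$ has a complex structure.
\end{theorem}

\begin{proof}
None of the conditions changes when a fixed function is added to all $f_a$, so we assume $f_1=0$. Clearly (1) implies (2). If (2) holds, choose $\mu$ with $\mu\cdot u=1$. Then $(\sigma v)(x)=(-1)^{\mu\cdot x}v(x+u)$ defines a complex structure.

Assume (3). Each $v$ is orthogonal to $\sigma v$, so $\sigma$ preserves each of the $q+1$ bases up to signs. For the standard basis this says that
\[
(\sigma v)(x)=\eta(x)\,v(\tau x),
\]
where $\tau$ is an involution of $\F_2^m$, $\eta$ takes the values $\pm1$, and $\eta(\tau x)=-\eta(x)$. For the basis of $f_1$ it says that $\eta=\sigma\one$ is a character up to sign. Replacing $\sigma$ by $-\sigma$ if necessary, we may assume that $X=\{x:\eta(x)=1\}$ is a hyperplane through $0$. The involution $\tau$ exchanges $X$ with its complement.

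Define a real isometry $\gamma:\mathbb R^{2q}\to\CC^X$ by
\[
\gamma(v)(x)=\frac{1+\ii}{\sqrt2}\,\bigl(v(x)-\ii\,v(\tau x)\bigr)\qquad(x\in X).
\]
Then $\gamma(\sigma v)=\ii\gamma(v)$, and so $\gamma(v)\gamma(w)^*=\langle v,w\rangle+\ii\langle v,\sigma w\rangle$. It follows that each real basis gives an orthonormal basis of $\CC^X$, after proportional vectors are identified. These $q+1$ bases are mutually unbiased, because $2\cdot2^{-m}=1/q$. The standard basis gives the standard basis up to scalars. For a Boolean function $f$, checking the four values of $(f(x),f(\tau x))$ shows that
\begin{equation}\label{eq:gray}
\gamma\bigl(2^{-m/2}(-1)^f\bigr)=q^{-1/2}\,\ii^{\hat\ell+2g},\qquad g(x)=f(x),\quad\ell(x)=f(x)+f(\tau x).
\end{equation}
Thus we have a quaternary complete set in $\CC^X$.

Apply Lemma \ref{lem:parity} to the vectors given by $f=0$ and $f(x)=\lambda\cdot x$. It shows that $\lambda\cdot(x+\tau x)$ is constant on $X$ for every $\lambda$. Hence $\tau x=x+u$ on $X$ for a fixed $u\notin X$.

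Let $\phi_a=\hat\ell_a+2g_a$ correspond to $f_a$ under (\ref{eq:gray}). If $\lambda\cdot u=0$, then $f_a(x)+\lambda\cdot x$ corresponds to $\phi_a(x)+2\lambda\cdot x$, and every linear form on $X$ arises from such a $\lambda$. So the $\phi_a$ form a mubent set on $X$, with $\phi_1=0$. By Theorem \ref{thm:main} and Lemma \ref{lem:quad}(1), $\deg\ell_a\le1$ and $\deg g_a\le2$. Finally,
\[
f_a(x+tu)=g_a(x)+t\,\ell_a(x)\qquad(x\in X,\ t\in\F_2),
\]
so $\deg f_a\le2$.
\end{proof}

\begin{remark}
The sets attached to cyclic bent functions are a special case. If $f(x,t)=g(x)+t\ell(x)$ is cyclic bent on $\F_q\times\F_2$ and $\phi=\hat\ell+2g$, then the bases of \cite[Section IV]{DMTX18} are the bases $\cB(\phi_a)$ with $\phi_a(x)=\phi(ax)$. Since $\phi_0$ is constant, Theorem \ref{thm:main} forces $\deg f=2$. Thus the examples of higher degree sought in the last open problem of \cite{DMTX18} cannot be obtained even by giving up the cyclic symmetry of the mubent set.
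\end{remark}

\section{$\Z_4$-linear Preparata-like and Kerdock-like codes}\label{sec:codes}

The Lee weights of $0,1,2,3\in\Z_4$ are $0,1,2,1$. The Gray map is an isometry from $\Z_4^q$ with the Lee metric onto $\F_2^{2q}$ with the Hamming metric \cite{HKCSS94}. We call a subgroup $\cP$ of $\Z_4^q$ a \emph{$\Z_4$-linear Preparata-like code} if it has $4^{q-n-1}$ words and minimum Lee distance at least $6$. With $m=n+1$, its Gray image has length $2^m$ and $2^{2^m-2m}$ words, like the extended Preparata code. The dual $\cP^\perp$ is then a \emph{$\Z_4$-linear Kerdock-like code} \cite{BPRZ03}. Two codes are \emph{equivalent} if they differ by permuting and negating coordinates.

For a normalised commutative presemifield $\bS$ of order $q$, let $\cP_\bS$ be the code whose parity-check matrix has the columns $(1,r_\bS(x))^\top$, $x\in V$.

\begin{theorem}\label{thm:codes}
Let $n\ge2$ and $q=2^n$. A subgroup of $\Z_4^q$ is a Preparata-like code if and only if $n$ is odd and the subgroup is equivalent to $\cP_\bS$ for some normalised commutative presemifield $\bS$ of order $q$.
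\end{theorem}

The sufficiency of the condition is known \cite{CCKS97,SZ14}. The following lemma is closely related to the structural results of \cite{BPRZ03}, and we give a direct proof. We write $e_j$ for the unit vectors of $\Z_4^q$.

\begin{lemma}\label{lem:syn}
Every $\Z_4$-linear Preparata-like code of length $q$ is equivalent to a code whose parity-check matrix has the columns $(1,d)^\top$, $d\in D$, where $D$ is a $(q,q,q,1)$ relative difference set in $\Z_4^n$ containing $0$.
\end{lemma}

\begin{proof}
Let $\Sigma=\Z_4^q/\cP$, a group of order $4q^2$, and let $s_j$ be the image of $e_j$. The elements $2s_j$ are nonzero and distinct, since $\cP$ has no word of Lee weight $2$ or $4$. So the $2$-group $2\Sigma$ has order at least $2q$. It is contained in the kernel $K$ of multiplication by $2$, and $\#(2\Sigma)\cdot\#K=4q^2$. Hence $2\Sigma=K$ and $\Sigma\cong\Z_4^{n+1}$.

Consider the Cayley graph of $\Sigma$ with connection set $\{\pm s_j\}$. It is regular of degree $2q$. Let $E$ be the image in $\Sigma$ of the set of words of Lee weight $0$ or $2$. These words have distinct images, so
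\[
\#E=1+\binom{2q}{2}=2q^2-q+1 .
\]
An edge inside $E$ would give a codeword of Lee weight at most $5$ with odd coordinate sum. So $E$ is an independent set. If $-\nu$ is the least eigenvalue of the graph, Hoffman's bound \cite[Section 3.5]{BH12} gives
\[
\frac{2q^2-q+1}{4q^2}\le\frac{\nu}{2q+\nu}.
\]
Since $(2q^2-q+1)(2q-1)>4q^2(q-1)$, this forces $\nu>2q-2$. The eigenvalues are the sums $\sum_j2\,\mathrm{Re}\,\chi(s_j)$, where $\chi$ is a character of $\Sigma$, and each summand is $0$ or $\pm2$. Therefore some character satisfies $\chi(s_j)=-1$ for all $j$.

The $s_j$ generate $\Sigma$, so $\chi$ has order $2$. As $\Sigma$ is free over $\Z_4$, we have $\chi=(-1)^\kappa$ for a homomorphism $\kappa:\Sigma\to\Z_4$. Each $\kappa(s_j)$ is odd, and after negating some coordinates we may assume that $\kappa(s_j)=1$ for all $j$. Then $\Sigma=\Z_4s_1\oplus\ker\kappa$ with $\ker\kappa\cong\Z_4^n$, and $s_j=(1,d_j)$ with $d_1=0$.

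The $2d_j$ are distinct, so $d_j-d_k\notin2\Z_4^n$ for $j\ne k$. If $d_j-d_k=d_{j'}-d_{k'}$ with $j\neq k$, then $e_j-e_k-e_{j'}+e_{k'}$ is a codeword of Lee weight at most $4$. It must be zero, which gives $(j,k)=(j',k')$. So the $q^2-q$ differences cover $\Z_4^n\setminus2\Z_4^n$ exactly once.
\end{proof}

\begin{IEEEproof}[Proof of Theorem \ref{thm:codes}]
By Lemma \ref{lem:syn} and Theorem \ref{thm:rds}, every Preparata-like code is equivalent to some $\cP_\bS$. Indeed, applying an automorphism of $\Z_4^n$ to $D$ does not change the code.

It remains to decide when $\cP_\bS$ is Preparata-like. Write $r=r_\bS$. The rows of the parity-check matrix are independent modulo $2$, so $\#\cP_\bS=4^{q-n-1}$.

A nonzero codeword of Lee weight $w\le5$ is a sum of $w_+$ vectors $e_x$ and $w_-$ vectors $-e_x$, where $w_++w_-=w$. The first parity check gives $w_+\equiv w_-\pmod4$. The cases $w_+=w_-\in\{1,2\}$ are excluded because $D_\bS$ is a relative difference set. So the codeword is $\pm(e_{x_1}+e_{x_2}+e_{x_3}+e_{x_4})$, where
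\begin{equation}\label{eq:four}
r(x_1)+r(x_2)+r(x_3)+r(x_4)=0 .
\end{equation}
Conversely, a solution of (\ref{eq:four}) gives a nonzero codeword of Lee weight at most $4$ unless $x_1=x_2=x_3=x_4$. Thus $\cP_\bS$ is Preparata-like if and only if (\ref{eq:four}) has only these $q$ trivial solutions.

For a character $\chi$ of $\Z_4^n$ put $S_\chi=\sum_x\chi(r(x))$. The trivial character gives $S_\chi=q$. The other characters that are trivial on $2\Z_4^n$ give $S_\chi=0$. For each of the remaining $q^2-q$ characters, $S_\chi$ is a Gaussian integer of norm $q$, so $S_\chi^4=\pi^{4n}=(-1)^nq^2$. The number of solutions of (\ref{eq:four}) is therefore
\[
q^{-2}\sum_\chi S_\chi^4=q^2+(-1)^n(q^2-q).
\]
This equals $q$ exactly when $n$ is odd.
\end{IEEEproof}

\begin{remark}
The dual of $\cP_\bS$ consists of the functions $Q_M(x)+2\lambda\cdot x+c$ with $M$ in the span of $B_1,\dots,B_n$. This span is an additively closed symmetric spread set. Hence, up to equivalence, every $\Z_4$-linear Kerdock-like code is one of the $\Z_4$-Kerdock codes of \cite{CCKS97}.
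\end{remark}

\section{Summary and concluding remarks}\label{sec:conc}

We have proved the following results.
\begin{enumerate}
\item Every mubent set of functions $\F_2^n\to\Z_4$ comes from a symplectic spread (Theorem \ref{thm:main}).
\item Every planar function in characteristic two has algebraic degree at most $2$ (Theorem \ref{thm:planar}).
\item For even $q$, every abelian $(q,q,q,1)$ relative difference set comes from a commutative semifield (Theorem \ref{thm:rds}). Every plane of order $q$ with an abelian collineation group of order $q^2$ is then a translation plane or the dual of one (Theorem \ref{thm:plane}).
\item Homogeneous quaternary complete sets of MUBs of $\CC^{2^n}$ come from symplectic spreads (Theorem \ref{thm:mub}). A binary Kerdock set has quadratic sums exactly when its codebook has a complex structure (Theorem \ref{thm:real}).
\item The $\Z_4$-linear Preparata-like codes are the codes of commutative semifields of odd dimension over $\F_2$ (Theorem \ref{thm:codes}).
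\end{enumerate}

These theorems reduce each of the objects to symplectic spreads or to commutative semifields. They do not enumerate the latter, of which there are many \cite{KW04}.

Our method does not settle the case of an arbitrary binary Kerdock set. There the matrix $\Phi$ has $2^{m-1}$ rows and $2^m$ columns, so Lemma \ref{lem:gram}(3) is not available. It also does not cover quaternary complete sets whose bases come from different Hadamard matrices. We therefore close with two questions.

\begin{orp}
Does the codebook of every binary Kerdock set admit a complex structure? Equivalently, is the sum of any two members of a binary Kerdock set quadratic?
\end{orp}

\begin{orp}
Does Theorem \ref{thm:mub} hold without the assumption of homogeneity?
\end{orp}

\end{document}
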